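\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{\bf Remark}
\newtheorem{Eg}[Thm]{\bf Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ConvD}{\overset{d}{\rightarrow}}

\title{Limit theorems for the number of level-set clusters\\ of two-dimensional gradient fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the clusters into which a level $h$ cuts the two-dimensional discrete Gaussian free field, or a uniformly convex Ginzburg--Landau field, in a domain of size $N$. The number of sign clusters has mean of order $N^2(\log N)^{-1/2}$, variance of order $N^4(\log N)^{-3}$ and a universal non-Gaussian limit law. More generally, the limit law is (a) in the sum of the first two Wiener chaoses for bounded $h$, (b) Gaussian for $1\ll|h|\ll\log N$, and (c) that of the total mass of a Liouville measure when $h$ is a fixed fraction of the maximum of the field. The three kinds of convergence hold jointly.
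\end{abstract}

\section{Introduction}

The number of connected components of a level set is a basic non-local statistic of a random field. Under weak dependence it obeys a central limit theorem, with a variance proportional to the volume (\cite{Penrose,BMM}). Under long-range dependence one expects the larger variances and the Wiener chaos limits that are familiar for local statistics (\cite{DM,Taqqu}).

McAuley and Muirhead \cite{MM} studied the cluster count of the Gaussian free field on $\ZZ^d$, $d\ge3$. They obtained Gaussian limits at non-critical levels for $d\ge4$, and Gaussian or non-Gaussian limits, according to the level, for $d=3$. Their method rests on the chaos expansion of a stationary Gaussian field. It does not cover the plane, where there is no stationary free field, nor fields which are not Gaussian. As far as we know, neither the order of the variance nor the limit law of the number of sign clusters was known in the plane, even for the free field. We determine both, for a class of non-Gaussian fields, and we treat the other levels as well.

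Let $V\in C^2(\mathbb R)$ be even, with $V''$ Lipschitz and $0<c_-\le V''\le c_+<\infty$. For a finite set $U\subset\ZZ^2$ and a function $\psi$ on its outer boundary $\partial U$, the \emph{Ginzburg--Landau measure} $\PP_U^\psi$ has density proportional to
\[
\exp\Big(-\sum V(\phi(x)-\phi(y))\Big),\qquad \phi=\psi\text{ on }\partial U,
\]
where the sum runs over the edges $\{x,y\}$ meeting $U$. A quadratic $V$ gives the discrete Gaussian free field.

Fix a bounded, simply connected domain $D\subset\mathbb R^2$ with smooth boundary, and put $D_N=ND\cap\ZZ^2$. Let $\phi_N$ have law $\PP^0_{D_N}$ and vanish outside $D_N$. We study
\begin{equation}\label{e:count}
\cN_N(h)=\#\big\{\text{connected components of }\{\phi_N>h\}\text{ or of }\{\phi_N<h\}\text{ contained in }D_N\big\},
\end{equation}
where components are taken in $\ZZ^2$. Thus $\cN_N(0)$ is the number of sign clusters. We write
\[
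n=\log N
\]
throughout. If $\Phi$ denotes the continuum free field that arises as the scaling limit of $\phi_N$, then the fluctuations of (\ref{e:count}) are governed by:
\begin{enumerate}[(a)]
\item the integrals of $\Phi$ and of its Wick square, if $h$ is bounded;
\item the integral of $\Phi$ alone, if $1\ll|h|\ll n$;
\item the exponential of $\Phi$, if $h$ is proportional to $n$.
\end{enumerate}

The proof is a reduction to one function of one variable. Given the field outside a large disc, the expected contribution of the centre to (\ref{e:count}) is close to $q(h-M)$, where $M$ is a circle average and $q$ is a deterministic profile. We show that $(\log q)'(t)\sim-t/n$ and that the smaller scales do not matter. The three cases then come from
\[
q(h-M)/q(h)\approx\exp\big((hM-M^2/2)/n\big).
\]

The main outside input is Miller's harmonic coupling \cite{Miller}. The idea of using it to turn harmonic averages into a random walk, and thereby to compute exponential moments, is due to Belius and Wu \cite{BW}. See also \cite{Wu} for a local limit theorem for the height at one site. For the Gaussian field, case (c) is close to the theorem of Biskup and Louidor \cite{BL} on intermediate level sets, so the novelty in that case is the general potential $V$. The use of $L^r$ norms with $r$ near $1$ in case (c) is borrowed from branching random walks (\cite{Biggins}).

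Section \ref{s:review} recalls the known results that we need. The theorems are stated in Section \ref{s:results} and proved in Section \ref{s:proofs}. Appendix \ref{a:llt} contains a local limit estimate and Appendix \ref{a:ld} the large deviation estimates.

\section{Review of results on gradient fields}\label{s:review}

The constants $c,C>0$ do not depend on $N$ and may change from line to line. The following properties are standard (\cite{BrL,DGI,Funaki}).
\begin{enumerate}[(G1)]
\item Given $\phi$ outside $U'\subset U$, its law in $U'$ is the Ginzburg--Landau measure with the induced boundary values. Adding a constant to $\psi$ adds it to $\phi$. The law $\PP^0_U$ is symmetric. Linear functionals of $\phi$ have log-concave laws, and the density of $\phi(x)$, $x\in U$, is at most $C$.
\item \emph{(Comparison.)} The laws $\PP_U^\psi$ and $\PP_U^{\psi'}$ can be coupled so that $\min(\psi-\psi')\le\phi-\phi'\le\max(\psi-\psi')$.
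\item \emph{(Brascamp--Lieb inequality.)} Let $G_U$ be the Green function of simple random walk killed on leaving $U$. If $L=\sum a(x)\phi(x)$, then for every $\psi$,
\[
\E_U^\psi\exp(L-\E_U^\psi L)\le\exp\Big(C\sum a(x)a(y)G_U(x,y)\Big).
\]
\end{enumerate}
If $U$ has diameter $O(e^k)$, then (G2), (G3) and a union bound give
\begin{equation}\label{e:max}
\PP_U^\psi\big(\min\psi-k^2\le\phi\le\max\psi+k^2\text{ on }U\big)\ge1-Ce^{-ck^3}.
\end{equation}
We denote by $\PP_\infty$ the ergodic gradient Gibbs measure on $\ZZ^2$ with zero tilt (\cite{FS}). It has the Markov property in (G1), and its increments $\phi(x)-\phi(y)$ are centred and sub-Gaussian with variance parameter $C\log(1+|x-y|)$.

Let $G$ be $2\pi$ times the Dirichlet Green function of $D$, so that $G(z,z')\sim-\log|z-z'|$ near the diagonal. Let $\Phi$ be the centred Gaussian field with covariance $G$.

\begin{Thm}\label{t:clt}\textbf{(Scaling limit; Theorem 1.1 in \cite{Miller}, following \cite{NS}.)}
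There is $g>0$, depending only on $V$, such that for all $f\in C_c^\infty(D)$,
\[
N^{-2}\sum_xf(x/N)\phi_N(x)\ConvD\sqrt g\int_Df\Phi .
\]
\end{Thm}

We divide the field by $\sqrt g$, which preserves the assumptions on $V$, and \textbf{assume from now on that $g=1$}. For the Gaussian field this means $V(u)=u^2/(4\pi)$.

Let $B_k=\{y\in\ZZ^2:|y|<\lfloor e^k\rfloor\}$ and $\PP_k^\psi=\PP_{B_k}^\psi$. Call $\psi:\partial B_k\to\mathbb R$ \emph{regular} if $\osc\psi:=\max\psi-\min\psi\le k^3$.

\begin{Thm}\label{t:coupling}\textbf{(Harmonic coupling; Theorem 1.2 in \cite{Miller}.)}
There are $\beta\in(0,1)$ and $c,C>0$ with the following property. For regular $\psi$, one can couple $\phi\sim\PP_k^\psi$ and $\phi'\sim\PP_k^0$ so that, with probability at least $1-Ce^{-ck}$, the difference $\phi-\phi'$ is discrete harmonic in
\[
B_k^-=\{y\in\ZZ^2:|y|<e^k-e^{\beta k}\}.
\]
\end{Thm}

For large $j$, let $A_j\phi$ be the value at $0$ of the harmonic extension of $\phi$ from $\partial B_j^-$. For $L=A_j\phi$, the quadratic form in (G3) equals $G_U(0,0)-G_{B_j^-}(0,0)$. The Green function of a disc of radius $R$ at its centre is $\frac2\pi\log R+\mathrm{const}+O(1/R)$ (\cite{LL}). Hence, for $U=B_k$, this form is at most
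\begin{equation}\label{e:form}
Ce^{-(1-\beta)k}\quad\text{if }j=k,\qquad\qquad C(k-j)\quad\text{if }j<k.
\end{equation}

Let $\Phi_\epsilon(z)$ be the average of $\Phi$ on the circle of radius $\epsilon$ around $z$, for $z\in D^\epsilon=\{z\in D:\operatorname{dist}(z,\partial D)>\epsilon\}$. A harmonic average over a macroscopic circle can be approximated by smooth averages in the quadratic form of (G3). Theorem \ref{t:clt} therefore implies that the harmonic averages of $\phi_N$ at radius $(\epsilon+o(1))N$ converge to $\Phi_\epsilon$ in finite-dimensional distributions.

Our limit laws are built from
\begin{equation}\label{e:limits}
Z_1=\lim_{\epsilon\to0}\int_{D^\epsilon}\Phi_\epsilon,\qquad
Z_2=\lim_{\epsilon\to0}\int_{D^\epsilon}(\Phi_\epsilon^2-\E\Phi_\epsilon^2),\qquad
\mu_\gamma=\lim_{\epsilon\to0}\int_{D^\epsilon}\epsilon^{\gamma^2/2}e^{\gamma\Phi_\epsilon}.
\end{equation}
The first two limits exist in $L^2$. They lie in the first and second Wiener chaos, with $\Var Z_1=\iint G$ and $\Var Z_2=2\iint G^2$. The third exists in $L^1$ for $|\gamma|<2$ and is the total mass of the \emph{Liouville measure} (\cite{DS,Ber}).

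\section{Convergence results for the cluster count}\label{s:results}

For a configuration $\phi$, let $\cC(\phi)$ be the sign cluster of the origin, taken to be empty if $\phi(0)=0$. Let $\cC'(\phi)$ be the set of its sites that have a neighbour outside it. Put
\[
I(\phi)=\mathbf 1\{0\in\cC'(\phi)\},\qquad
F_s(\phi)=\frac{I(\phi)\,\mathbf 1\{|\cC(\phi)|\le s\}}{|\cC'(\phi)|},\qquad F_\infty=\lim_{s\to\infty}F_s,
\]
with $0/0=0$. Thus $F_\infty$ spreads the unit weight of a finite cluster over its boundary sites. The potential $V$ enters the results only through its normalization and the constant
\begin{equation}\label{e:kappa}
\kappa=\E_\infty\int_{\mathbb R}F_\infty(\phi-t)\,dt .
\end{equation}
The integral depends only on the gradient of $\phi$. Moreover,
\begin{equation}\label{e:Gamma}
I(\phi-t)\neq0\quad\Longrightarrow\quad|\phi(0)-t|\le\Gamma:=\max_{|y|=1}|\phi(y)-\phi(0)|,
\end{equation}
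so $\kappa\le2\E_\infty\Gamma<\infty$. The clusters with one site show that $\kappa>0$.

We begin with bounded levels, which include the sign clusters.

\begin{Thm}\label{t:A}\textbf{(Bounded Levels.)}
Let $h\in\mathbb R$ be fixed. As $N\to\infty$,
\[
\E\cN_N(h)\sim\frac{\kappa|D|N^2}{\sqrt{2\pi n}},\qquad
\Var\cN_N(h)\sim\frac{\kappa^2N^4}{2\pi n^3}\Big(h^2\iint G+\frac12\iint G^2\Big),
\]
and
\[
\frac{\sqrt{2\pi}\,n^{3/2}}{\kappa N^2}\big(\cN_N(h)-\E\cN_N(h)\big)\ConvD hZ_1-\frac12Z_2 .
\]
\end{Thm}
The proof is in Section \ref{s:AB}.

\begin{Eg}
Let $\lambda_1\le\lambda_2\le\dots$ be the Dirichlet eigenvalues of $-\Delta$ in $D$, and let $\xi_i$ be independent standard normal variables. Expanding $\Phi$ in eigenfunctions gives, for the sign clusters,
\[
\frac{(\log N)^{3/2}}{N^2}\big(\cN_N(0)-\E\cN_N(0)\big)\ConvD\kappa\sqrt{\frac\pi2}\,\sum_{i\ge1}\frac{1-\xi_i^2}{\lambda_i}.
\]
The limit has a negative third moment, so it is not Gaussian.
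\end{Eg}

When the level grows, the linear term takes over.

\begin{Thm}\label{t:B}\textbf{(Moderate Levels.)}
Let $h=h_N$ satisfy $|h|\to\infty$ and $h=o(n)$. Then
\[
\E\cN_N(h)=\frac{\kappa|D|N^2}{\sqrt{2\pi n}}\exp\Big(-(1+o(1))\frac{h^2}{2n}+o(1)\Big)
\]
and
\[
\frac nh\Big(\frac{\cN_N(h)}{\E\cN_N(h)}-1\Big)\ConvD\frac{Z_1}{|D|},
\]
with convergence of the variances.
\end{Thm}
This is also proved in Section \ref{s:AB}. At levels of order $n$, the count no longer concentrates around its mean.

\begin{Thm}\label{t:C}\textbf{(Logarithmic Levels.)}
Let $h=h_N$ satisfy $h/n\to\gamma$, where $0<|\gamma|<2$. Then $\E\cN_N(h)=N^{2-\gamma^2/2+o(1)}$ and
\[
\frac{\cN_N(h)}{\E\cN_N(h)}\ConvD\frac{\mu_\gamma}{\E\mu_\gamma}.
\]
\end{Thm}
The proof is in Section \ref{s:C}.

\begin{Rem}
If $|\gamma|>2$, then Lemma \ref{l:ld}(ii) and a union bound show that $\cN_N(h)=0$ with probability tending to one. We do not treat the extremal case $|\gamma|=2$.
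\end{Rem}

\begin{Thm}\label{t:D}\textbf{(Mixed Case.)}
For any finite family of levels of the three kinds, the convergences in Theorems \ref{t:A}, \ref{t:B} and \ref{t:C} hold jointly, with the same field $\Phi$ in (\ref{e:limits}).
\end{Thm}
The proof is in Section \ref{s:D}.

\begin{Eg}
For fixed $h\ne0$, the pair $\big(\cN_N(h)-\cN_N(-h),\,\cN_N(h)+\cN_N(-h)\big)$, centred and scaled as in Theorem \ref{t:A}, converges to $(2hZ_1,-Z_2)$. The first component is Gaussian and is uncorrelated with the second. They are not independent, since
\[
\E Z_1^2Z_2=2\int_D\Big(\int_DG(z,z')\,dz'\Big)^2dz>0.
\]
\end{Eg}

\section{Proofs of the convergence results}\label{s:proofs}

\subsection{Harmonic averages}

All scale indices below are large integers. For $\psi$ on $\partial B_k$, put $M(\psi)=\E_k^\psi A_k\phi$. By (G3) and (\ref{e:form}), for small $\delta>0$ and every $\psi$,
\begin{equation}\label{e:conc}
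\PP_k^\psi\big(|A_k\phi-M(\psi)|>\tfrac12e^{-\delta k}\big)\le Ce^{-\delta k}.
\end{equation}
The first lemma says that regular boundary values act near the centre as the constant $M(\psi)$.

\begin{Lem}\label{l:markov}
There is $\delta\in(0,1/4)$ such that, for regular $\psi$, the coupling of Theorem \ref{t:coupling} has the following properties outside an event of probability $Ce^{-\delta k}$:
\begin{enumerate}[(i)]
\item $|A_j\phi-A_j\phi'-M(\psi)|\le e^{-\delta k}$ for $j\le k$;
\item $|\phi(y)-\phi'(y)-M(\psi)|\le e^{-\delta k}+Ck^3e^{-k}|y|$ for $|y|\le e^k/2$;
\item the restriction of $\phi$ to $\partial B_{k-1}$ is regular.
\end{enumerate}
Moreover, $\E_k^\psi A_j\phi$ for $j\le k$, and $\E_k^\psi\phi(y)$ for $|y|\le1$, equal $M(\psi)+o(1)$, uniformly as $k\to\infty$.
\end{Lem}

\begin{proof}
Suppose that $u=\phi-\phi'$ is harmonic in $B_k^-$. Then $A_ju=u(0)=A_k\phi-A_k\phi'$ for $j\le k$. Since $M(0)=0$, (i) follows from (\ref{e:conc}).

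By (\ref{e:max}) we may assume that $\osc\phi'\le2k^2$ and $\osc u\le k^3+4k^2$. The gradient estimate for harmonic functions gives (ii). By Harnack's inequality there is $\theta<1$ such that the oscillation of $\phi$ on $\partial B_{k-1}$ is at most $2k^2+\theta(k^3+4k^2)\le(k-1)^3$. This is (iii).

For the last claim, take expectations in (i) and (ii). The field $\phi'$ is centred. The exceptional event is handled by the Cauchy--Schwarz inequality, because the left-hand sides have second moments $O(k^6)$.
\end{proof}

Let $Y_k$ be independent variables, where $Y_k$ has the law of $A_{k-1}\phi$ under $\PP_k^0$. They are symmetric, log-concave and uniformly sub-Gaussian. By Theorem \ref{t:clt} for the disc, $Y_k\ConvD N(0,1)$. Put $S_{j,k}=Y_{j+1}+\dots+Y_k$. As $j\to\infty$, locally uniformly in $\lambda$,
\begin{equation}\label{e:mgfS}
\log\E e^{\lambda S_{j,k}}=(\lambda^2/2+o(1))(k-j).
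\end{equation}

\begin{Lem}\label{l:walk}
Let $\psi$ be regular, let $\phi\sim\PP_k^\psi$, and let $\psi_j$ be the restriction of $\phi$ to $\partial B_j$, $j\le k$. One can couple $\psi_j$ and $S_{j,k}$ so that, outside an event of probability $Ce^{-\delta j}$, $\psi_j$ is regular and
\[
|M(\psi_j)-M(\psi)-S_{j,k}|\le Ce^{-\delta j}.
\]
Moreover, for every $K$ there is $\eta\in(0,1)$ such that, uniformly in $|\lambda|\le K$ and $(1-\eta)k\le j\le k$,
\begin{equation}\label{e:mgfM}
\E_k^\psi e^{\lambda(M(\psi_j)-M(\psi))}=(1+o(1))\,\E e^{\lambda S_{j,k}}.
\end{equation}
\end{Lem}

\begin{proof}
The sequence $\psi_k,\psi_{k-1},\dots$ is a Markov chain. If $\psi_i$ is regular, generate the next step with the coupling of Lemma \ref{l:markov} at scale $i$, and set $Y_i=A_{i-1}\phi'$. Otherwise sample $Y_i$ independently. The conditional law of $Y_i$ does not depend on the previous steps, so the $Y_i$ are independent. By Lemma \ref{l:markov} and (\ref{e:conc}), a regular $\psi_i$ yields a regular $\psi_{i-1}$ with
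\[
|M(\psi_{i-1})-M(\psi_i)-Y_i|\le Ce^{-\delta i},
\]
except with probability $Ce^{-\delta i}$. Summing over $i>j$ proves the first claim.

By Jensen's inequality, (G3), (\ref{e:form}) and the last claim of Lemma \ref{l:markov}, both exponentials in (\ref{e:mgfM}) have second moments at most $Ce^{CK^2(k-j)}$. For small $\eta$, the exceptional event therefore contributes $o(1)$ to both expectations. Since $\E e^{\lambda S_{j,k}}\ge1$, (\ref{e:mgfM}) follows.
\end{proof}

The next two lemmas are proved in Appendices \ref{a:llt} and \ref{a:ld}. The second is needed only for logarithmic levels.

\begin{Lem}\label{l:llt}
Let $f$ be the density of $S_{j,j+v}$. As $j,v\to\infty$, we have $f(0)\sim(2\pi v)^{-1/2}$ and
\[
(\log f)''(u)=-\frac{1+o(1)}v\qquad\text{uniformly in }|u|\le10v .
\]
\end{Lem}

\begin{Lem}\label{l:ld}
Fix $K$. The following hold uniformly in $|\lambda|\le K$ and $t\in\mathbb R$.
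\begin{enumerate}[(i)]
\item Uniformly in $\psi$ with $\osc\psi\le Kk^2$,
\[
\E_k^\psi e^{\lambda(\phi(0)-M(\psi))}=e^{\lambda^2k/2+o(k)},\qquad
\E_k^\psi I(\phi-t)\le e^{-\lambda(t-M(\psi))+\lambda^2k/2+o(k)}.
\]
\item Uniformly in $x\in D_N$,
\[
\E e^{\lambda\phi_N(x)}\le e^{\lambda^2n/2+o(n)},\qquad
\E I(\phi_N(x+\cdot)-t)\le e^{-\lambda t+\lambda^2n/2+o(n)}.
\]
\item For $|t|\le3k$, $\ \PP_k^0\big(\cC(\phi-t)=\{0\}\big)\ge e^{-t^2/(2k)-o(k)}$.
\end{enumerate}
\end{Lem}

We now pass to $D_N$. Let $k_x$ be the largest $k$ such that $x+B_k\subset D_N$. Since $\partial D$ is smooth,
\begin{equation}\label{e:strip}
\#\{x\in D_N:k_x\le j\}\le CN^2e^{-(n-j)},\qquad G_{D_N}(x,x)\le\tfrac2\pi k_x+C.
\end{equation}
For $j\le k_x$, let $\cF_{x,j}$ be generated by $\phi_N$ outside $x+B_j$, and let
\[
M_{x,j}=\E\big[A_j\phi_N(x+\cdot)\mid\cF_{x,j}\big].
\]
This is $M(\psi)$ for the boundary values $\psi$ on $x+\partial B_j$. By Jensen's inequality and (G3),
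\begin{equation}\label{e:subg}
\E e^{\lambda M_{x,j}}\le e^{C\lambda^2(1+k_x-j)},\qquad\lambda\in\mathbb R.
\end{equation}
If $0\le n-j=o(n)$ and $\lambda$ is bounded, there is the sharper bound
\begin{equation}\label{e:sharp}
\E e^{\lambda M_{x,j}}\le Ce^{(\lambda^2/2+o(1))(n-j)}.
\end{equation}
To get it, condition on $\cF_{x,k_x}$ and use (\ref{e:mgfM}), (\ref{e:mgfS}) and (\ref{e:subg}). Irregular boundary values contribute $o(1)$, by (\ref{e:max}) and the Cauchy--Schwarz inequality.

\begin{Lem}\label{l:block}
Let $1\le r\le2$ and $j\le n$. For $x$ in a subset of $\{x:k_x\ge j\}$, let $d_x$ be a function of $\phi_N$ on $x+(B_j\cup\partial B_j)$ with $\E[d_x\mid\cF_{x,j}]=0$. Then
\[
\Big\|\sum_xd_x\Big\|_r\le CN^2e^{-2(1-1/r)(n-j)}\max_x\|d_x\|_r .
\]
\end{Lem}

\begin{proof}
Split $\ZZ^2$ into $O(e^{2j})$ sublattices of spacing $3\lceil e^j\rceil$. Each has $O(N^2e^{-2j})$ points in $D_N$. Within one sublattice, the $d_x$ are independent and centred given the field outside all the discs. The von Bahr--Esseen inequality \cite{vBE} gives $\E|\sum d_x|^r\le2\sum\E|d_x|^r$ there. Now add the $L^r$ norms over the sublattices.
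\end{proof}

\subsection{Reduction to a function of the harmonic averages}

By symmetry we may assume $h\ge0$. We choose an even integer $b$, a number $a$ and a base scale $j_*$, all depending on $N$. Here $u\ll v$ means $u=o(v)$.

\medskip\noindent\emph{Case I: $h=o(n)$.} Put $\gamma=0$ and choose
\[
h^2/n+\log n\ll b\ll\sqrt n+h,\qquad a=b,\qquad j_*=b.
\]

\noindent\emph{Case II: $h/n\to\gamma\in(0,2)$.} Fix $r\in(1,2]$ and $\epsilon_0\in(0,1/2)$ with $r\gamma^2<4$ and $\gamma^2<4(1-\epsilon_0)$. Let $\omega_N=o(n)$ bound all the error terms in Lemma \ref{l:ld}, for $K=10/\epsilon_0^2$ and $\epsilon_0n\le k\le n$. Choose
\[
\omega_N+\log n\ll b\ll n,\qquad\sqrt{bn}\ll a\ll n,\qquad j_*=\lfloor n\rfloor-2b.
\]
These error terms are then $o(b)$.

\medskip
In both cases put
\[
j_0=\lfloor n\rfloor-b,\qquad s=e^{\delta b/4},\qquad w=e^{-h^2/(2n)},\qquad X_x=F_s(\phi_N(x+\cdot)-h).
\]
Call a random variable \emph{negligible} if its $L^2$ norm in Case I, or its $L^1$ norm in Case II, is $O(we^{-cb})$. In Case I we have $w=e^{-o(b)}$, so a bounded variable with $L^1$ norm $O(e^{-cb})$ is negligible.

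Let $p(t)=\E^0_{j_*}F_s(\phi-t)$. In Case I, $p(t)\le Ce^{-ct^2/b}$ by (\ref{e:Gamma}) and (G3), and we redefine $p$ to be zero for $|t|>b$. This changes $p$ and its integral by $O(e^{-cb})$. The profiles are the even functions
\[
q_j(t)=\E\,p(t-S_{j_*,j})\in[0,1],\qquad j_0\le j\le n.
\]
We write $\bar q=q_{\lfloor n\rfloor}(h)$.

\begin{Lem}\label{l:profile}
Uniformly in $j_0\le j\le n$ and $|m|\le a$,
\begin{equation}\label{e:ratio}
\log\frac{q_j(h-m)}{q_j(h)}=
\begin{cases}
\dfrac{hm-m^2/2}{n}+o\Big(\dfrac{h|m|+m^2}n\Big)&\text{in Case I},\\[2ex]
\gamma m+o(1+|m|)&\text{in Case II},
\end{cases}
\end{equation}
and
\begin{equation}\label{e:scale}
q_j(h)=\bar q\,e^{-(\gamma^2/2+o(1))(\lfloor n\rfloor-j)},\qquad\bar q=we^{o(b)}.
\end{equation}
In Case I, more precisely,
\begin{equation}\label{e:qbar}
\bar q=\kappa(2\pi n)^{-1/2}\exp\big(-(1+o(1))h^2/(2n)+o(1)\big).
\end{equation}
\end{Lem}

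\begin{proof}
Let $v=j-j_*$ and let $f$ be the density of $S_{j_*,j}$. Since $f$ is even, Lemma \ref{l:llt} gives
\begin{equation}\label{e:score}
(\log f)'(u)=-(1+o(1))u/v,\qquad|u|\le10v.
\end{equation}

\emph{Case I.} Here $v\sim n$. Given $t$, let $W$ have density $f(t-u)p(u)/q_j(t)$ in $u$, so that $|W|\le b$. Then
\[
(\log q_j)'(t)=\E(\log f)'(t-W),\qquad
(\log q_j)''(t)=\E(\log f)''(t-W)+\Var\big((\log f)'(t-W)\big).
\]
If $h\le\sqrt n$, then $b\ll\sqrt n$ and the variance is $O(b^2/n^2)=o(1/n)$ for $|t|\le n$. As $q_j$ is even, the second identity gives $(\log q_j)'(t)=-(1+o(1))t/n$. If $h>\sqrt n$, then $b\ll h$, and the first identity gives the same conclusion for $|t-h|\le b$. Integrating yields (\ref{e:ratio}).

Next we show that $\int p\to\kappa$. Under $\PP_\infty$, the values on $\partial B_b$ are regular with probability tending to one. By Lemma \ref{l:markov}(ii), we can couple this field with $\phi'\sim\PP_b^0$ so that, with probability tending to one, they differ on $\{|y|\le s\}$ by a constant plus $O(e^{-\delta b})$. The functional $F_s$ depends only on the signs at these sites. The two values of $\int F_s(\cdot-t)\,dt$ then differ by $O(s^2e^{-\delta b})=o(1)$. Both are bounded in $L^2$ by (\ref{e:Gamma}). Monotone convergence in (\ref{e:kappa}) now gives $\int p\to\kappa$.

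Finally, $(h-u)^2/n=h^2/n+o(1+h^2/n)$ for $|u|\le b$. Hence Lemma \ref{l:llt} gives (\ref{e:qbar}), and the same formula for every $q_j(h)$.

\emph{Case II.} Here $b\le v\le2b$. Let $|t-h|\le a+1$ and $\lambda=t/j_*=\gamma+o(1)$. Since $\mathbf 1\{\cC=\{0\}\}\le F_s\le I$, Lemma \ref{l:ld}(i) gives
\[
p(t-u)\le\exp\big(-t^2/(2j_*)+\lambda u+o(b)\big)\qquad\text{for all }u.
\]
By Lemma \ref{l:ld}(iii) this is an equality for $|u|\le10v$, because then $u^2/j_*=o(b)$. Using (\ref{e:mgfS}) and Chernoff's bound, we obtain
\[
q_j(t)=\int f(u)p(t-u)\,du=\exp\Big(-\frac{t^2}{2j_*}+\frac{\lambda^2v}2+o(b)\Big)=\exp\Big(-\frac{t^2}{2j}+o(b)\Big),
\]
and all but a fraction $o(1)$ of the integral comes from a window $u=(\gamma+o(1))v$. The same is true of $q_j(t-m)=\int f(u-m)p(t-u)\,du$ for $|m|\le1$. In that window $f(u-m)/f(u)=e^{\gamma m+o(1)}$ by (\ref{e:score}). Therefore $q_j(t-m)/q_j(t)=e^{\gamma m+o(1)}$ for $|m|\le1$, and iteration gives (\ref{e:ratio}).

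In both cases we have shown that $\bar q=we^{o(b)}$. It remains to use $q_{j+1}(h)=\E q_j(h-Y_{j+1})$. The event $|Y_{j+1}|>a$ has probability at most $2e^{-ca^2}=o(q_j(h))$. So (\ref{e:ratio}) gives $q_{j+1}(h)/q_j(h)=e^{\gamma^2/2}+o(1)$, which proves (\ref{e:scale}).
\end{proof}

Define
\[
Q_{x,j}=q_j\big(h-M_{x,j}\mathbf 1\{|M_{x,j}|\le a\}\big).
\]

\begin{Lem}\label{l:cond}
The difference $\E[X_x\mid\cF_{x,j}]-Q_{x,j}$ is negligible, uniformly in $x$ and $j_0\le j\le k_x\wedge n$.
\end{Lem}

\begin{proof}
In Case II, the failure probability of the harmonic coupling may be much larger than $w$. We therefore use that coupling only down to the scale $i=j_*-b/2$, and use (G2) below it.

Translate $x$ to the origin and write $\phi$ for the translated field. Condition on the values on $\partial B_j$. Apply Lemma \ref{l:walk} from scale $j$ to scale $j_*$, and then Lemma \ref{l:markov} at scale $j_*$. If irregular boundary values occur, sample the auxiliary variables independently. This produces $S=S_{j_*,j}$ and $\phi'\sim\PP^0_{j_*}$, independent of each other and of the values on $\partial B_j$. The field
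\[
\phi^*=\phi'+S+M_{x,j}
\]
satisfies $|\phi-\phi^*|\le Ce^{-\delta b}$ on $\partial B_i$, outside an event $\mathcal B$ with $\PP(\mathcal B)\le Ce^{-\delta j_*}$. Here we used (\ref{e:max}) at scale $j$, and $b\gg\log n$.

Now resample both fields inside $B_i$ with the coupling (G2). By (G1) this preserves their laws given the values on $\partial B_j$. The conditional expectation of $F_s(\phi^*-h)$ given these values is $q_j(h-M_{x,j})$, up to $O(e^{-cb})$ in Case I. By (\ref{e:subg}), the probability $\PP(|M_{x,j}|>a)\le2e^{-ca^2/b}$ is negligible. So it suffices to show that
\begin{equation}\label{e:goal}
\E|F_s(\phi-h)-F_s(\phi^*-h)|=O(we^{-cb}).
\end{equation}

Off $\mathcal B$, the two terms differ only if $|\phi(y)-h|\le Ce^{-\delta b}$ for some $|y|\le s$. The density of $\phi(y)$ on $[h-1,h+1]$ is at most $we^{o(b)}$. In Case I this holds because the density is bounded. In Case II the density is even and unimodal, hence at most $\PP(\phi(y)\ge h-2)$ there, and Lemma \ref{l:ld}(ii) applies. The contribution to (\ref{e:goal}) is thus at most $Cs^2e^{-\delta b}we^{o(b)}=O(we^{-cb})$.

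On $\mathcal B$, the contribution in Case I is at most $\PP(\mathcal B)\le Ce^{-\delta b}$. In Case II, note that $\mathcal B$ is determined before the resampling, and that $n-i=O(b)$. By (\ref{e:max}), (G3) and $a^2\gg bn$, outside an event of probability $N^{-3}$ both boundary conditions $\psi$ on $\partial B_i$ satisfy $\osc\psi\le2n^2$ and $|M(\psi)|\le a$. Lemma \ref{l:ld}(i) with $\lambda=\gamma$ then bounds the conditional expectation of each term by $N^{-\gamma^2/2+o(1)}$. The contribution is at most $N^{-3}+N^{-\delta-\gamma^2/2+o(1)}$. This suffices, since $we^{-cb}=N^{-\gamma^2/2+o(1)}$.
\end{proof}

Fix a positive integer $\ell$ and put $J=\lfloor n\rfloor-\ell$.

\begin{Lem}\label{l:reduction}\textbf{(Reduction.)}
Up to $N^2$ times a negligible variable, $\cN_N(h)$ equals $T_1+T_2+T_3$, where
\[
T_1=\sum_{x:\,k_x\ge J}Q_{x,J},\qquad
T_2=\sum_{j=j_0}^{J-1}\ \sum_{x:\,k_x=j}Q_{x,j},\qquad
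T_3=\sum_{j=j_0}^{J-1}\ \sum_{x:\,k_x>j}\big(Q_{x,j}-\E[Q_{x,j}\mid\cF_{x,j+1}]\big).
\]
\end{Lem}

\begin{proof}
Write $I_x=I(\phi_N(x+\cdot)-h)$. A finite cluster with more than $s$ sites meets at least $\sqrt s$ rows or at least $\sqrt s$ columns, so it has at least $\sqrt s$ boundary sites. Hence
\[
0\le\cN_N(h)-\sum_{k_x\ge j_0}X_x\le\sum_{k_x<j_0}I_x+s^{-1/2}\sum_{x\in D_N}I_x .
\]
The right side is $N^2$ times a negligible variable. This follows from (\ref{e:strip}), together with $I_x\le1$ in Case I and Lemma \ref{l:ld}(ii) in Case II.

Put $X_{x,j}=\E[X_x\mid\cF_{x,j}]$. We claim that $N^{-2}\sum_{k_x\ge j_0}(X_x-X_{x,j_0})$ is negligible. In Case I this is Lemma \ref{l:block} with exponent $2$.

In Case II let $j_1=\lceil\epsilon_0n\rceil$. We have $\|X_x\|_r\le(\E I_x)^{1/r}\le we^{(1-1/r)\gamma^2n/2+o(n)}$. By Lemma \ref{l:block} and the choice of $\epsilon_0$,
\[
\Big\|\sum_x(X_x-X_{x,j_1})\Big\|_r\le N^{2-c}w.
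\]
Now let $j_1\le j\le j_0$ and $\lambda=h/n$. Let $\mathcal G$ be the event that the oscillation on $x+\partial B_j$ is at most $2n^2$. Its complement can be ignored by (\ref{e:max}). On $\mathcal G$, Lemma \ref{l:ld}(i) gives
\[
X_{x,j}\le e^{-\lambda h+\lambda M_{x,j}+\lambda^2j/2+o(b)},\qqu\quad
e^{r\lambda M_{x,j}}=e^{-r^2\lambda^2j/2+o(b)}\,\E\big[e^{r\lambda\phi_N(x)}\mid\cF_{x,j}\big].
\]
With Lemma \ref{l:ld}(ii), these imply $\|X_{x,j}\|_r\le we^{(r-1)\lambda^2(n-j)/2+o(b)}$. Lemma \ref{l:block} then gives
\[
\Big\|\sum_x(X_{x,j}-X_{x,j+1})\Big\|_r\le N^2w\exp\Big(-(r-1)\Big(\frac2r-\frac{\lambda^2}2\Big)(n-j)+o(b)\Big).
\]
Since $r\gamma^2<4$ and $n-j\ge b$, summing over $j_1\le j<j_0$ proves the claim.

Finally, in both cases,
\[
X_{x,j_0}=X_{x,J\wedge k_x}+\sum_{j_0\le j<J\wedge k_x}\big(X_{x,j}-\E[X_{x,j}\mid\cF_{x,j+1}]\big).
\]
This has at most $b+1$ terms. By Lemma \ref{l:cond} we may replace $X_{x,j}$ by $Q_{x,j}$ in each of them.
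\end{proof}

We also need the limit of sums such as $T_1$. It is enough to prove the theorems along subsequences on which $n-\lfloor n\rfloor$ converges, say to $\vartheta$. Then $e^J/N\to\epsilon:=e^{-\ell-\vartheta}$.

\begin{Lem}\label{l:top}
Jointly for finitely many continuous functions $H$ of at most exponential growth, and with convergence of moments,
\[
N^{-2}\sum_{k_x\ge J}H(M_{x,J})\ConvD\int_{D^\epsilon}H(\Phi_\epsilon(z))\,dz .
\]
\end{Lem}

\begin{proof}
By (\ref{e:conc}) and the consequence of Theorem \ref{t:clt} noted in Section \ref{s:review}, the variables $M_{\lfloor Nz\rfloor,J}$, $z\in D^\epsilon$, converge to $\Phi_\epsilon(z)$ in finite-dimensional distributions. By (\ref{e:subg}), all moments of $H(M_{x,J})$ are bounded uniformly in $N$ and $x$.

Replace each side by $|D^\epsilon|$ times the average over $L$ independent uniform points of $D^\epsilon$. This causes an $L^2$ error $O(L^{-1/2})+o(1)$, and the averages converge in law for fixed $L$. Let $L\to\infty$ and use Theorem 3.2 of \cite{Bill}.
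\end{proof}

\subsection{Proof of Theorems \ref{t:A} and \ref{t:B}}\label{s:AB}

We are in Case I. Put $\sigma_N=N^2\bar q(1+h)/n$. Since $\bar q=we^{o(b)}$ and $b\gg\log n$, the error in Lemma \ref{l:reduction} is $o(\sigma_N)$ in $L^2$.

The right side of (\ref{e:ratio}) is $o(|m|)$, because $h+a=o(n)$. Hence, for $|m|\le a$,
\[
|q_j(h-m)-q_j(h)|\le Cq_j(h)\,\frac{h|m|+m^2}n\,e^{o(|m|)}.
\]
By (\ref{e:subg}) and (\ref{e:scale}), for large $N$ and $j_0\le j\le J$,
\begin{equation}\label{e:Ql2}
\|Q_{x,j}-q_j(h)\|_2\le C\bar q\,\frac{1+h}n\,e^{(n-j)/2},\qquad q_j(h)\le\bar q\,e^{(n-j)/2}.
\end{equation}
Apply (\ref{e:strip}) and the triangle inequality to $T_2$, and Lemma \ref{l:block} with exponent $2$ to $T_3$. Each supplies a factor $N^2e^{-(n-j)}$, so
\begin{equation}\label{e:T23}
\|T_2-\E T_2\|_2+\|T_3\|_2\le C\sigma_Ne^{-\ell/2},\qquad\E T_2\le CN^2\bar qe^{-\ell/2},
\end{equation}
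with $C$ independent of $\ell$.

For fixed $\ell$ we have $q_J(h)\sim\bar q$. By (\ref{e:ratio}) and (\ref{e:subg}), uniformly in $x$,
\[
\Big\|Q_{x,J}-q_J(h)-\frac{\bar q}n\Big(hM_{x,J}-\frac12M_{x,J}^2\Big)\Big\|_2=o\Big(\bar q\,\frac{1+h}n\Big).
\]
In particular $\E T_1\sim|D^\epsilon|N^2\bar q$. Using (\ref{e:T23}) and letting $\ell\to\infty$, we get
\[
\E\cN_N(h)\sim|D|N^2\bar q.
\]
Together with (\ref{e:qbar}), this gives both formulas for the mean. We also obtain
\begin{equation}\label{e:approxI}
\limsup_{N\to\infty}\bigg\|\frac{\cN_N(h)-\E\cN_N(h)}{\sigma_N}-\frac1{(1+h)N^2}\sum_{k_x\ge J}\Big(hM_{x,J}-\frac{M_{x,J}^2-\E M_{x,J}^2}2\Big)\bigg\|_2\le Ce^{-\ell/2}.
\end{equation}

Now use Lemma \ref{l:top} with $H(m)=m$ and $H(m)=m^2$. Then let $\ell\to\infty$, using (\ref{e:limits}) and Theorem 3.2 of \cite{Bill}. It follows that $(\cN_N(h)-\E\cN_N(h))/\sigma_N$ converges in law to $(hZ_1-Z_2/2)/(1+h)$ if $h$ is fixed, and to $Z_1$ if $h\to\infty$. The variances converge as well, since the approximations hold in $L^2$. Substituting the value of $\sigma_N$ gives the two theorems. \qed

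\subsection{Proof of Theorem \ref{t:C}}\label{s:C}

We are in Case II. The error in Lemma \ref{l:reduction} is $o(N^2\bar q)$ in $L^1$. By (\ref{e:ratio}), (\ref{e:scale}) and (\ref{e:sharp}), for $j_0\le j\le J$,
\[
\E Q_{x,j}\le C\bar q\,e^{o(n-j)},\qquad
\|Q_{x,j}\|_r\le C\bar q\,e^{((r-1)\gamma^2/2+o(1))(n-j)}.
\]
Apply (\ref{e:strip}) to $T_2$ and Lemma \ref{l:block} to $T_3$. Since $r\gamma^2<4$,
\[
\|T_2\|_1+\|T_3\|_r\le CN^2\bar qe^{-c\ell}.
\]
For fixed $\ell$, Lemma \ref{l:profile} and (\ref{e:subg}) give $\|Q_{x,J}-\bar q\,e^{\gamma M_{x,J}-\gamma^2\ell/2}\|_1=o(\bar q)$, uniformly in $x$. Therefore
\begin{equation}\label{e:approxII}
\limsup_{N\to\infty}\bigg\|\frac{\cN_N(h)}{N^2\bar q}-\frac1{N^2}\sum_{k_x\ge J}e^{\gamma M_{x,J}-\gamma^2\ell/2}\bigg\|_1\le Ce^{-c\ell}.
\end{equation}
Here $e^{-\gamma^2\ell/2}=e^{\gamma^2\vartheta/2}\epsilon^{\gamma^2/2}$. By Lemma \ref{l:top} and (\ref{e:limits}), $\cN_N(h)/(N^2\bar q)$ converges in law to $e^{\gamma^2\vartheta/2}\mu_\gamma$, and the means converge. The factor $e^{\gamma^2\vartheta/2}$ cancels when we divide by the mean. Finally, $\bar q=N^{-\gamma^2/2+o(1)}$ by (\ref{e:scale}). \qed

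\subsection{Proof of Theorem \ref{t:D}}\label{s:D}

The variables $M_{x,J}$ in (\ref{e:approxI}) and (\ref{e:approxII}) do not depend on the level. For negative levels, apply these approximations to $-\phi_N$. Thus every normalized count is approximated in probability by sums of functions of the same variables $M_{x,J}$. These sums converge jointly by Lemma \ref{l:top}. Letting $\ell\to\infty$ as before gives the joint limit. \qed

\appendix

\section{The density of the random walk}\label{a:llt}

\begin{proof}[Proof of Lemma \ref{l:llt}]
Tilt the law of each $Y_i$ by the factor $e^{\lambda Y_i}$, where $|\lambda|\le11$. The $Y_i$ are uniformly sub-Gaussian and converge to $N(0,1)$. So, uniformly in $\lambda$ and $i>j$, the tilted laws approach $N(\lambda,1)$ together with their moments. For $|u|\le10v$ we can therefore choose $\lambda$ so that the tilted sum has mean $u$. Tilting does not change $(\log f)''$.

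Each tilted density is log-concave with variance $1+o(1)$. It is thus bounded and unimodal, and its characteristic function $\chi_i$ satisfies $|\chi_i(\xi)|\le C/|\xi|$. Also $|\chi_i(\xi)|\le1-c\xi^2$ near zero, and $|\chi_i(\xi)|\to e^{-\xi^2/2}$ locally uniformly. Together these give
\[
|\chi_i(\xi)|\le(1+c\xi^2)^{-1/4},\qquad\xi\in\mathbb R.
\]
Under the tilted law, the characteristic function of $(S_{j,j+v}-u)/\sqrt v$ tends to $e^{-\xi^2/2}$, by Lyapunov's theorem. For $v\ge8$ it is bounded by $(1+c\xi^2/v)^{-v/4}\le(1+c\xi^2/8)^{-2}$.

By Fourier inversion and dominated convergence, the density of this variable and its first two derivatives converge to those of the standard normal law. Evaluating at zero gives $v(\log f)''(u)\to-1$. The choice $u=\lambda=0$ gives the asymptotics of $f(0)$.
\end{proof}

\section{Large deviation estimates}\label{a:ld}

The iteration in part (i) follows the idea of \cite{BW}. We give the proof because we need two-sided bounds that are uniform in the boundary values.

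\begin{proof}[Proof of Lemma \ref{l:ld}]
(i) Fix $\lambda$ and put $L_k(\psi)=k^{-1}\log\E_k^\psi e^{\lambda(\phi(0)-M(\psi))}$. Define
\[
\Lambda^+=\sup_K\ \limsup_{k\to\infty}\ \sup_{\osc\psi\le Kk^2}L_k(\psi),\qquad
\Lambda^-=\inf_K\ \liminf_{k\to\infty}\ \inf_{\osc\psi\le Kk^2}L_k(\psi).
\]
By Lemma \ref{l:markov}, Jensen's inequality and (G3), we have $0\le\Lambda^-\le\Lambda^+\le C\lambda^2$.

Take $\eta$ from Lemma \ref{l:walk} for this $\lambda$, and let $j=\lceil(1-\eta)k\rceil$. By (G1),
\[
e^{kL_k(\psi)}=\E_k^\psi\big[e^{\lambda(M(\psi_j)-M(\psi))}e^{jL_j(\psi_j)}\big].
\]
If $\osc\psi\le Kk^2$, then $\osc\psi_j\le(K+2)k^2=O(j^2)$ except with probability $Ce^{-ck^3}$. By the Cauchy--Schwarz inequality and (G3), the exceptional event contributes $o(1)$ both to this expectation and to (\ref{e:mgfM}). Hence (\ref{e:mgfM}) and (\ref{e:mgfS}) give
\[
\Lambda^+\le\eta\lambda^2/2+(1-\eta)\Lambda^+,\qquad\Lambda^-\ge\eta\lambda^2/2+(1-\eta)\Lambda^-.
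\]
So $\Lambda^+=\Lambda^-=\lambda^2/2$. The convergence is locally uniform in $\lambda$ by convexity.

By (\ref{e:Gamma}), $I(\phi-t)\le e^{\lambda(\phi(0)-t)+|\lambda|\Gamma}$. Every exponential moment of $\Gamma$ is bounded, by (G3) and the last claim of Lemma \ref{l:markov}. The second estimate follows from H\"older's inequality, with the exponent on $e^{\lambda(\phi(0)-M(\psi))}$ tending to one.

\medskip
(ii) If $k_x\le cn$ with $c$ small, the first bound follows from (G3) and (\ref{e:strip}). Otherwise, condition on $\cF_{x,k_x}$ and use (i), (\ref{e:subg}) and $k_x\le n+C$. Boundary values with oscillation above $2n^2$ contribute $o(1)$, as before. The bound for $I$ follows as in (i), since the increments of $\phi_N$ are centred.

\medskip
(iii) Let $\rho$ be the density of $\phi(0)$ under $\PP_k^0$. It is even, bounded and log-concave. By (i) and the G\"artner--Ellis theorem, $\phi(0)/k$ satisfies a large deviation principle with speed $k$ and rate $u^2/2$. Since $\rho$ is monotone on each half-line,
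\[
\log\rho(u)=-u^2/(2k)+o(k),\qquad|u|\le5k.
\]
Concavity then gives $|(\log\rho)'(u)|\le C$ for $|u|\le4k$. Differentiating the density and using the symmetry of $B_k$, we find, for each neighbour $y$ of the origin,
\[
-(\log\rho)'(u)=4\,\E_k^0\big[V'(u-\phi(y))\mid\phi(0)=u\big].
\]

Given $\phi(0)=u$, the variance of $\phi(y)$ is bounded, by (G3) in the punctured disc. The function $V'$ is Lipschitz and $|V'(z)|\ge c_-|z|$. So the conditional mean of $u-\phi(y)$ is bounded for $|u|\le4k$. Hence there is $C_1$ such that, with conditional probability at least $1/2$, the values at all four neighbours lie within $C_1$ of $u$.

Integrate this over $u\in[t-C_1-1,t-C_1)$. With probability at least $e^{-t^2/(2k)-o(k)}$, all four values lie in $[t-2C_1-1,t)$. Given any such values, $\phi(0)>t$ with probability at least $c$, and then $\cC(\phi-t)=\{0\}$.
\end{proof}

\end{document}
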